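# Endpoint smoothing in modulation spaces and decoupling without ε-loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension, we determine exactly when the Schrödinger propagator maps $M^s_{p,q}(\mathbb R^d)$ into $L^p(\mathbb R^d\times[-1,1])$, for $p\ge2$ and $s\neq0$. To do so we remove the $N^\varepsilon$ loss from the Bourgain–Demeter $\ell^2$ decoupling inequality for all $p>2+4/d$. By a second argument we remove it from $\ell^q$ decoupling for all $2\le p<2+4/d$ and $q>2$.

## 1. Introduction

Let $(\Box_k)_{k\in\mathbb Z^d}$ be the usual smooth decomposition into unit frequency cubes, and let $\|f\|_{M^s_{p,q}}=\big\|\langle k\rangle^s\|\Box_kf\|_p\big\|_{\ell^q}$. For $2\le p\le\infty$ and $1\le q\le\infty$ we study
$$\|e^{it\Delta}f\|_{L^p(\mathbb R^d\times[-1,1])}\lesssim\|f\|_{M^s_{p,q}}.\tag{1}$$
Put
$$P=\frac{2(d+2)}d,\qquad \alpha(p,q)=d-\frac{d+2}p-\frac dq,\qquad s_*=\max\Big(0,\ \frac d2-\frac dq,\ \alpha(p,q)\Big).$$

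### Previous results

Schippa [S, Theorem 1.1] proved (1) for $s>s_*$ when $q\ge2$ or $p\le P$. He also proved it for $s=0$ when $q=1$ or $(d,p,q)=(1,4,2)$. Lu [L, Theorem 1.3] obtained (1) for $s>s_*$ in the whole range, and for $s=0$ when $q\le p'$. The strict inequalities reflect the $N^\varepsilon$ loss in the decoupling theorem of Bourgain and Demeter [BD].

For $d=1$, Guth, Maldague and Wang [GMW] reduced that loss to a power of $\log N$. Following the sharp estimates on $\mathbb T$ of Deng, Fan, Guo, Guo and Luo [DFGGL], Du [D] recently proved lossless $\ell^2$ decoupling for the parabola for $p<6$, and a lossless weak $L^6$ bound.

For $d\ge2$, lossless estimates are known for special classes of data. They hold for periodic data when $p>P$ ([B], [BD], Killip–Vişan [KV]), and for $L^p$-Sobolev data when $p>2+4/(d+1)$ (Rogers–Seeger [RS]). Bourgain's conjecture [B] that the periodic $L^2\to L^p$ estimate is lossless for all $p<P$ remains open for $d\geq 2$; see [WX]. On $\mathbb T^2$, Herr and Kwak [HK] proved it with a logarithmic loss.

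To my knowledge, no case of (1) with $s=s_*>0$ has appeared before.

### New results

**Theorem 1.** *Let $d\ge1$ and suppose $s_*>0$. Then (1) holds if and only if either $s>s_*$, or*
$$s=s_*,\qquad P<p<\infty,\qquad q\le p.$$

For example, (1) holds on $M^{d/2-(d+2)/p}_{p,2}$ for all $P<p<\infty$.

To state the decoupling result, let $N$ be a power of two. Let $\mathcal D_N$ be the partition of $[-\frac12,\frac12)^d$ into half-open cubes $\theta$ of side $1/N$, with centres $\xi_\theta$. Fix $a\ge1$, write $a\theta$ for the closed concentric dilate, and set
$$\Gamma^a_\theta=\{(\xi,\omega):\ \xi\in a\theta,\ |\omega-|\xi|^2|\le aN^{-2}\}.$$
An *$N$-family of width $a$* is a collection $(F_\theta)_{\theta\in\mathcal D_N}$ of bounded functions on $\mathbb R^{d+1}$ such that $F_\theta$ has spectrum (Fourier support) in $\Gamma_\theta^a$. We write
$$F=\sum_\theta F_\theta,\qquad \|F\|_{p,q}=\Big(\sum_\theta\|F_\theta\|_p^q\Big)^{1/q}.$$

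**Theorem 2.** *The inequality*
$$\|F\|_p\le C_{d,p,q,a}\,N^{s_*}\|F\|_{p,q}$$
*holds for all $N$-families in each of the following cases:*

*(a) $P<p<\infty$ and $\alpha(p,q)>0$, which includes every $q\ge2$;*

*(b) $2\le p<P$ and $q>2$.*

Thus $\ell^pL^p$ decoupling for the paraboloid is lossless at every exponent $p\geq2$ other than $P$. Theorem 2 is new for $d\ge2$. For $d=1$ it can also be deduced from [D].

**Corollary 3.** *Let $(p,q)$ be as in Theorem 2 and let $\Xi\subset[-N/2,N/2)^d$ be any $1$-separated set. Then*
$$\Big(N^{-d}\int_0^1\!\int_{[0,N]^d}\Big|\sum_{\xi\in\Xi}c_\xi e^{i(x\cdot\xi+t|\xi|^2)}\Big|^pdx\,dt\Big)^{1/p}\lesssim N^{s_*}\|c\|_{\ell^q}.$$

Case (a) extends the scale-invariant periodic estimates to frequencies with no arithmetic structure. Case (b) proves Bourgain's subcritical conjecture, in every dimension, for coefficients of comparable modulus on a positive proportion of a lattice cube.

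I do not settle the remaining cases of (1), in which $s=s_*=0$. They contain Bourgain's conjecture for general coefficients.

### Sources of the ideas

Part (a) rests on a $TT^*$ argument on sparse sets. It is in the spirit of the $\varepsilon$-removal arguments of [B], [KV] and Tao [T], but uses no major arcs. Part (b) combines a weighted form of the refined decoupling of Guth, Iosevich, Ou and Wang [GIOW] (compare [CLPY]) with a high–low splitting as in [GMW]. The gain for the high part is that of velocity averaging [GLPS]. The summation over dyadic frequencies follows the strategy of [RS] and uses an argument of Garsia [G].

## 2. Preliminaries

We write $z=(x,t)$. The scales $N,K,L,\rho$ are powers of two. Implicit constants may depend on $d$, the exponents, the width and $\varepsilon$, but not on the scales.

**Grouping and rescaling.** For $\rho\le N$ and $\tau\in\mathcal D_\rho$, put $F_\tau=\sum_{\theta\subset\tau}F_\theta$. Since $\Gamma^a_\theta\subset\Gamma^a_\tau$, the functions $F_\tau$ form a $\rho$-family of width $a$. The change of variables
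$$(x',t')=\big((x+2t\xi_\tau)/\rho,\ t/\rho^2\big),$$
together with a modulation, turns $(F_\theta)_{\theta\subset\tau}$ into an $(N/\rho)$-family of the same width. Put $|z|_\tau=|x'|+|t'|$.

Rescaling one bump function in this way gives Schwartz functions $\phi_\tau$ with $\widehat\phi_\tau=1$ near $\Gamma^a_\tau$, with spectrum in $\Gamma_\tau^{2a}$, and with
$$|\phi_\tau|\lesssim w_\tau:=\rho^{-d-2}(1+|z|_\tau)^{-d-2},\qquad\|w_\tau\|_1\sim1.$$
We also fix a Schwartz function $\psi$ on $\mathbb R^{d+1}$ with spectrum in the unit ball and $|\psi|\ge1$ on $B(0,10d)$.

**Quoted results.** The decoupling theorem [BD] states that every $N$-family satisfies
$$\|F\|_p\lesssim N^\varepsilon\|F\|_{p,2}\qquad(2\le p\le P,\ \varepsilon>0).\tag{2}$$
As usual, overlapping caps are handled by splitting into $O_a(1)$ separated subfamilies.

Strichartz's restriction theorem [St], integrated over vertical translates of the paraboloid, gives
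$$\int_{|\omega-|\xi|^2|\le\delta}|\widehat h|^2\lesssim\delta\|h\|_{P'}^2.\tag{3}$$
By duality, $\|u\|_P\lesssim\delta^{1/2}\|u\|_2$ whenever $u$ has spectrum in this region.

We also use the Riesz–Thorin theorem for mixed norms [BP], and the Marcinkiewicz theorem with restricted-type hypotheses [SW, Chapter V].

## 3. Critical decoupling on sparse sets

Tile $\mathbb R^{d+1}$ by half-open unit lattice cubes. Let $F^*(z)$ be the supremum of $|F|$ on the cube containing $z$. For $A\ge1$, call a union $E$ of these cubes *$A$-sparse* if
$$|E\cap B(z,r)|\le A(r/N)^d\qquad\text{for all }z\text{ and all }N\le r\le N^2.$$
On such a set, the loss $N^\varepsilon$ in (2) can be replaced by $A^\varepsilon$.

**Proposition 4.** *Let $E$ be $A$-sparse. For every $N$-family, every $\varepsilon>0$, every $z_0$ and every $N\le r\le N^2$,*
$$\|F^*\|_{L^P(E)}\lesssim A^\varepsilon\|F\|_{P,2},\tag{4}$$
$$\|F^*\|_{L^P(E\cap B(z_0,r))}\lesssim A^\varepsilon(r^dN^2)^{1/P}\|F\|_{\infty,2}.\tag{5}$$

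*Proof.* The spectrum of $F$ lies in a fixed ball, so $F^*(z)\lesssim\int|F(z-y)|\langle y\rangle^{-d-2}dy$. Translates of an $N$-family are $N$-families with the same norms. By Minkowski's inequality, it suffices to prove (4) and (5) with $F$ in place of $F^*$.

Choose $L$ with $A^4\le L<2A^4$. If $N<L^2$, then (4) follows from (2). Otherwise put $\rho=N/L\ge L$, and tile $\mathbb R^{d+1}$ by lattice cubes $B$ of side $\rho$, with centres $z_B$. For arbitrary functions $(G_\tau)_{\tau\in\mathcal D_\rho}$, let $u=\sum_\tau\phi_\tau*G_\tau$. We claim that
$$\sup_B\|u\|_{L^P(E\cap B)}\lesssim\rho^{d/2}\Big(\sum_\tau\|G_\tau\|_\infty^2\Big)^{1/2},\tag{6}$$
$$\Big(\sum_B\|u\|_{L^P(E\cap B)}^2\Big)^{1/2}\lesssim\rho^{-1}\Big(\sum_\tau\|G_\tau\|_2^2\Big)^{1/2}.\tag{7}$$

*Proof of (6).* Let $\psi_B(z)=\psi((z-z_B)/\rho)$. The functions $\psi_B\cdot(\phi_\tau*G_\tau)$ have boundedly overlapping spectra, all within $O(1/\rho)$ of the paraboloid. By the dual form of (3) and Plancherel's theorem,
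$$\|\psi_Bu\|_P^2\lesssim\rho^{-1}\|\psi_Bu\|_2^2\lesssim\rho^{-1}\rho^{d+1}\sum_\tau\|G_\tau\|_\infty^2.$$

*Proof of (7).* Choose fixed smooth compactly supported functions $0\le\chi_0,\chi_1\le1$ such that
$$\chi(\xi,\omega)=\chi_0(\xi)\,\chi_1\big(\rho^2(\omega-|\xi|^2)\big)$$
equals $1$ on the spectrum of $u$. We have $\|u\|_2^2\lesssim\sum\|G_\tau\|_2^2$. By duality it therefore suffices to show that, for $h$ supported in $E$ and $h_B=h1_B$,
$$\int\chi|\widehat h|^2=\sum_{B,B'}\int\chi\,\widehat{h_B}\,\overline{\widehat{h_{B'}}}\ \lesssim\ \rho^{-2}\sum_B\|h_B\|_{P'}^2.\tag{8}$$
Pairs $B,B'$ whose closures meet are controlled by (3) and Cauchy–Schwarz.

All other pairs are at distance at least $\rho$. The integral $\int\chi_0(\xi)e^{i(x\cdot\xi+t|\xi|^2)}d\xi$ is $O(|z|^{-d/2})$, and it decays rapidly in the region $|x|\ge C|t|$. The kernel $\check\chi$ is a constant multiple of this integral times $\rho^{-2}\check\chi_1(t/\rho^2)$. Hence
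$$|\check\chi(z)|\lesssim\rho^{-2}k(|z|),\qquad k(R)=R^{-d/2}(1+R/\rho^2)^{-d-2}.$$
Since $|E\cap B|\lesssim A$, we have $\|h_B\|_1\lesssim A^{1/2}\|h_B\|_{P'}$. A separated pair thus contributes at most
$$C\rho^{-2}A\,k(\operatorname{dist}(B,B'))\,\|h_B\|_{P'}\|h_{B'}\|_{P'}.$$

Every $B'$ meeting $E$ contains a unit cube of $E$. So the number of such $B'$ within distance $R\geq\rho$ of $B$ is
$$\lesssim A(1+R/N)^d(1+R/N^2).$$
For $R>N^2$ this follows by covering with balls of radius $N^2$. Summing over dyadic $R\ge\rho$, we bound the sum of $A\,k(\operatorname{dist}(B,B'))$ over separated $B'$ meeting $E$ by
$$CA^2\sum_{R\ge\rho}\frac{R^{-d/2}+R^{d/2}N^{-d}}{(1+R/\rho^2)^{d+1}}\lesssim A^2\big(\rho^{-d/2}+L^{-d}\big)\lesssim1.$$
Schur's test gives (8), and hence (7).

*Proof of (4).* Interpolate (6) and (7), with weights $2/(d+2)$ and $d/(d+2)$ respectively. The powers of $\rho$ cancel, and we obtain
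$$\|u\|_{L^P(E)}\lesssim\Big(\sum_\tau\|G_\tau\|_P^2\Big)^{1/2}.$$
Take $G_\tau=F_\tau$, so that $u=F$. By (2) and rescaling, $\|F_\tau\|_P^2\lesssim L^{2\varepsilon}\sum_{\theta\subset\tau}\|F_\theta\|_P^2$. As $L\sim A^4$, this proves (4).

*Proof of (5).* With $z_0=(x_0,t_0)$, put
$$\Psi(z,\xi)=\psi\Big(\frac{x-x_0+2(t-t_0)\xi}r,\ \frac{t-t_0}{N^2}\Big).$$
For $z\in B(z_0,r)$ and $\xi\in[-1,1]^d$ we have $|\Psi|\ge1$, and each $\xi$-derivative of $1/\Psi$ is uniformly bounded. Cut off in $\xi$ and expand in a Fourier series. For $z\in B(z_0,r)$ and $\xi\in[-\frac12,\frac12]^d$ this gives
$$\frac1{\Psi(z,\xi)}=\sum_{n\in\mathbb Z^d}e_n(z)e^{i\pi n\cdot\xi},\qquad|e_n(z)|\lesssim\langle n\rangle^{-d-1}.$$
Thus $F=\sum_ne_nF^n$ on $B(z_0,r)$, where $F^n_\theta=e^{i\pi n\cdot\xi_\theta}\Psi(\cdot,\xi_\theta)F_\theta$.

The spectrum of $\Psi(\cdot,\xi_\theta)$ lies in $\{(\eta,\omega):|\eta|\le1/N,\ |\omega-2\xi_\theta\cdot\eta|\le N^{-2}\}$. So each $(F^n_\theta)_\theta$ is an $N$-family of width $O_a(1)$, and
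$$\|F^n\|_{P,2}\lesssim(r^dN^2)^{1/P}\|F\|_{\infty,2}.$$
Apply (4) to each $F^n$ and sum in $n$. ∎

## 4. Proof of Theorem 2(a)

The next lemma shows that superlevel sets are automatically sparse. Put $H=N^{d/2}\|F\|_{\infty,2}$, so that $F^*\le H$. We may assume $H>0$.

**Lemma 5.** *For $\lambda\ge1$, the set $E_\lambda=\{F^*>H/\lambda\}$ is $C\lambda^{2P}$-sparse.*

*Proof.* Let $A\ge1$ be the least number for which $E_\lambda$ is $A$-sparse. It is finite, since trivially $A\lesssim N^{d+2}$. Apply (5) with $\varepsilon=1/(2P)$, and note that $H^P=N^{d+2}\|F\|_{\infty,2}^P$. For $N\le r\le N^2$ we get
$$(H/\lambda)^P|E_\lambda\cap B(z_0,r)|\lesssim A^{1/2}(r/N)^dH^P.$$
By minimality, $A\le\max(1,C\lambda^PA^{1/2})$. ∎

For $1\le2^n\le N$, let $\mathbb A_n$ be the operator that averages over the grid of boxes with spatial side $2^n$ and time length $4^n$. The case $n=0$ of the following proposition gives Theorem 2(a). The gain in $n$ is needed for Theorem 1.

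**Proposition 6.** *If $P<p<\infty$ and $\alpha(p,q)>0$, there is $\gamma>0$ such that*
$$\|\mathbb A_nF^*\|_p\lesssim2^{-\gamma n}N^{\alpha(p,q)}\|F\|_{p,q}\qquad(1\le2^n\le N).$$

*Proof.* **Step 1: two consequences of sparseness.** By Lemma 5 and (4),
$$\int_{E_\lambda}(F^*)^P\lesssim\lambda^\varepsilon\|F\|_{P,2}^P.$$
For any $P<p_1<\infty$, choosing $\varepsilon<p_1-P$ gives
$$\int(F^*)^{p_1}\le\sum_{i\ge1}(2^{1-i}H)^{p_1-P}\int_{E_{2^i}}(F^*)^P\lesssim H^{p_1-P}\|F\|_{P,2}^P.\tag{9}$$

Each box of $\mathbb A_n$ has volume $2^{n(d+2)}$ and is covered by $O(1)$ balls of radius $2^nN$. By Lemma 5, $E_\lambda$ occupies a fraction $O(\lambda^{2P}4^{-n})$ of it. Thus $\mathbb A_nF^*\lesssim H(\lambda^{-1}+\lambda^{2P}4^{-n})$. Optimizing in $\lambda$ gives
$$\|\mathbb A_nF^*\|_\infty\lesssim4^{-n/(2P+1)}H.\tag{10}$$

**Step 2: the case $q=2$.** Normalize $\|F\|_{p,2}=1$ and discard the vanishing $F_\theta$. Put $\mu_\theta=\|F_\theta\|_p^2$, so that $\sum\mu_\theta=1$, and let $\nu=\mu\otimes dz$. For functions $g=(g_\theta)$ define
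$$Tg=\sum_\theta\mu_\theta^{1/2}\,\phi_\theta*g_\theta.$$
The summands form an $N$-family of width $2a$. Since $\mu$ is a probability measure and $P\geq2$,
$$\|Tg\|_{P,2}\lesssim\|g\|_{L^P(\nu)},\qquad\|Tg\|_{\infty,2}\lesssim\|g\|_{L^\infty(\nu)}.$$
If $|g|\le1_\Omega$, then (9) gives, for every $P<p_1<\infty$,
$$\|(Tg)^*\|_{p_1}\lesssim N^{\alpha(p_1,2)}\nu(\Omega)^{1/p_1}.$$
The map $g\mapsto(Tg)^*$ is sublinear, and $\alpha(p_1,2)$ is affine in $1/p_1$. The Marcinkiewicz theorem therefore upgrades this to
$$\|(Tg)^*\|_{p_1}\lesssim N^{\alpha(p_1,2)}\|g\|_{L^{p_1}(\nu)}\qquad(P<p_1<\infty),$$
with constants independent of $\mu$. The same bound then holds for $\mathbb A_n(Tg)^*$. Fix $p_1\in(P,p)$ and interpolate with (10) to obtain
$$\|\mathbb A_n(Tg)^*\|_p\lesssim2^{-\gamma n}N^{\alpha(p,2)}\|g\|_{L^p(\nu)}.$$
Finally take $g_\theta=\mu_\theta^{-1/2}F_\theta$, for which $Tg=F$ and $\|g\|_{L^p(\nu)}=1$.

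**Step 3: other $q$.** For $q>2$, use $\|F\|_{p,2}\le N^{d/2-d/q}\|F\|_{p,q}$.

For $q<2$, the hypothesis $\alpha(p,q)>0$ says that $q>1$ and $p_1:=2p/q'>P$. Consider the map
$$(G_\theta)\mapsto\mathbb A_n\Big(\sum_\theta\phi_\theta*G_\theta\Big)^*.$$
Linearize it by choosing a point and a unimodular factor in each unit cube. It maps $\ell^1L^\infty$ to $L^\infty$ with norm $O(1)$, and Step 2 bounds it from $\ell^2L^{p_1}$ to $L^{p_1}$. Apply Riesz–Thorin with weight $2/q'$ on the second bound. Since $(2/q')\,\alpha(p_1,2)=\alpha(p,q)$, the claim follows. ∎

## 5. Proof of Theorem 2(b)

We show that decoupling at one large fixed scale $K$ is a strict contraction, up to a term that is already fully decoupled.

**Lemma 7 (weighted decoupling).** *Let $(F_\tau)$ be a $K$-family. Let $m_\tau$ be positive functions with*
$$m_\tau(z)\le(1+|z-z'|_\tau)^{d+2}\,m_\tau(z')\qquad\text{for all }z,z'.$$
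*Then*
$$\int|F|^P\Big(\sum_\tau m_\tau\Big)^{-2/d}\lesssim K^\varepsilon\sum_\tau\int|F_\tau|^Pm_\tau^{-2/d}.$$
*Cubes with $F_\tau=0$ may be omitted from both sums.*

*Proof.* Since $P/2-1=2/d$, Hölder's inequality gives, for $y_i\ge0$ and $m_i>0$,
$$\Big(\sum y_i^2\Big)^{P/2}\Big(\sum m_i\Big)^{-2/d}\le\sum y_i^Pm_i^{-2/d}.\tag{11}$$
For a dyadic cube $\sigma$ containing at least one retained $\tau$, put
$$m_\sigma=\sum_{\tau\subset\sigma}m_\tau,\qquad J(\sigma)=\int|F_\sigma|^Pm_\sigma^{-2/d}.$$
We claim that if $\sigma\in\mathcal D_\rho$, $L\ge2$ and $\rho L^2\le K$, then
$$J(\sigma)\le C_\varepsilon L^\varepsilon\sum_{\sigma'\in\mathcal D_{\rho L},\ \sigma'\subset\sigma}J(\sigma').\tag{12}$$

For $\tau\subset\sigma$ we have $|z|_\tau\lesssim(\rho/K)|z|_\sigma\le L^{-2}|z|_\sigma$. Rescale $\sigma$ to the unit cube. Then $(F_{\sigma'})$ is an $L$-family, and $m_\sigma$ and all $m_{\sigma'}$ satisfy
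$$m(z)\lesssim(1+|z-z'|/L^2)^{d+2}m(z').\tag{13}$$
Tile $\mathbb R^{d+1}$ by cubes $B$ of side $L^2$, and put $\psi_B(z)=\psi((z-z_B)/L^2)$. The functions $\psi_BF_{\sigma'}$ form an $L$-family of width $O_a(1)$. By (13), (2) and (11),
$$\begin{aligned}\int_B|F_\sigma|^Pm_\sigma^{-2/d}&\lesssim L^\varepsilon m_\sigma(z_B)^{-2/d}\Big(\sum_{\sigma'}\|\psi_BF_{\sigma'}\|_P^2\Big)^{P/2}\\&\le L^\varepsilon\sum_{\sigma'}m_{\sigma'}(z_B)^{-2/d}\|\psi_BF_{\sigma'}\|_P^P.\end{aligned}$$
By (13) and the rapid decay of $\psi$,
$$\sum_B|\psi_B(z)|^Pm_{\sigma'}(z_B)^{-2/d}\lesssim m_{\sigma'}(z)^{-2/d}.$$
Summing over $B$ proves (12).

Now fix $L$ so large that $C_\varepsilon\le L^\varepsilon$. Iterate (12) from $\rho=1$ until $\rho L^2>K$. The total cost is at most $K^{2\varepsilon}$. Each remaining $\sigma$ contains at most $L^{2d}$ cubes $\tau$. So Cauchy–Schwarz and (11), applied pointwise, give $J(\sigma)\le L^{dP}\sum_{\tau\subset\sigma}J(\tau)$. ∎

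For the rest of this section let $2<p<P$, let $(F_\theta)$ be an $N$-family with $F_\theta\in L^p$, and let $K\le N$. The norm $\|F\|_{p,2}$ always refers to the fine cubes $\theta$. For $\tau\in\mathcal D_K$ put
$$b_\tau=(|F_\tau|^2*w_\tau)^{1/2},\qquad g=K^{-d}\sum_\tau b_\tau^2,\qquad X=\max_\tau\|F_\tau\|_p.$$

**Lemma 8.** *There is $c=c(p)>0$ such that*
$$\|g\|_{p/2}\lesssim K^{-d}\|F\|_{p,2}^2+K^{-2c}X^2.$$

*Proof.* Let $\Pi$ be the spatial Fourier multiplier $\chi(N\eta)$, where $\chi\in C_c^\infty(\mathbb R^d)$ equals $1$ on the unit ball. Then $\Pi(F_\theta\overline{F_{\theta'}})=0$ unless $\operatorname{dist}(\theta,\theta')\lesssim1/N$. By Hölder's inequality,
$$\|\Pi (b_\tau^2)\|_{p/2}\lesssim\sum_{\theta\subset\tau}\|F_\theta\|_p^2.$$
This gives the first term.

Let $h_\tau=(1-\Pi)(b_\tau^2)$, so that $\|h_\tau\|_{p/2}\lesssim X^2$. Every point $(\eta,\omega)$ in the spectrum of $h_\tau$ satisfies $|\eta|\ge1/N$ and
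$$\eta=\xi-\xi',\qquad\omega=|\xi|^2-|\xi'|^2+O(N^{-2})\qquad\text{for some }\xi,\xi'\in a\tau.$$
Since $N^{-2}\le|\eta|/K$, this spectrum is a compact subset of the open cone
$$V_\tau=\Big\{(\eta,\omega):\ |\omega-2\xi_\tau\cdot\eta|<CK^{-1}\textstyle\sum_i|\eta_i|\Big\}.$$
These cones have two properties.

- Each point lies in $O(K^{d-1})$ of them. Indeed, choose $i$ with $|\eta_i|$ maximal. Once the other coordinates of $\xi_\tau$ are fixed, the $i$-th lies in an interval of length $O(1/K)$.
- Within each orthant of $\eta$, the cone is an intersection of $d+2$ half-spaces. By the boundedness of the Hilbert transform, the multipliers $1_{V_\tau}(D)$ are bounded on $L^r$ for each $1<r<\infty$, uniformly in $\tau$ and $K$.

For arbitrary functions $u_\tau$, consider the inequality
$$\Big\|K^{-d}\sum_\tau1_{V_\tau}(D)u_\tau\Big\|_r\le M_r\Big(K^{-d}\sum_\tau\|u_\tau\|_r^r\Big)^{1/r}.$$
The first property and Plancherel's theorem give $M_2\lesssim K^{-1/2}$. The second gives $M_r\lesssim1$ for every $1<r<\infty$. By interpolation, $M_{p/2}\lesssim K^{-2c}$ for some $c>0$. Take $u_\tau=h_\tau=1_{V_\tau}(D)h_\tau$. ∎

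**Lemma 9.** *There is $\gamma>0$ such that, with $C$ independent of $K$ and $N$, and $C_K$ independent of $N$,*
$$\|F\|_p\le C_K\|F\|_{p,2}+CK^{d/2-2\gamma}X.$$

*Proof.* Let $\beta=d(P-p)/2\in(0,2)$, and put $m_\tau=b_\tau^\beta$ whenever $F_\tau\neq0$. By the definition of $w_\tau$, these weights satisfy the hypothesis of Lemma 7.

Since $F_\tau=\phi_\tau*F_\tau$, Cauchy–Schwarz gives $|F_\tau|\lesssim b_\tau$. Hence
$$|F_\tau|^Pm_\tau^{-2/d}=|F_\tau|^Pb_\tau^{p-P}\lesssim|F_\tau|^p.$$
Also $\sum m_\tau\le K^dg^{\beta/2}$ by Hölder's inequality. Lemma 7 therefore yields
$$I:=\int|F|^Pg^{-(P-p)/2}\lesssim K^{2+\varepsilon}\sum_\tau\|F_\tau\|_p^p\le K^{d+2+\varepsilon}X^p.$$
Put $\kappa=1-p/P>0$. By Hölder's inequality and Lemma 8,
$$\|F\|_p\le I^{1/P}\|g\|_{p/2}^{\kappa/2}\lesssim K^\varepsilon(K^{d/2}X)^{1-\kappa}\big(\|F\|_{p,2}+K^{-c}K^{d/2}X\big)^\kappa.$$
Take $\varepsilon=c\kappa/2$ and apply Young's inequality to the term containing $\|F\|_{p,2}$. The lemma follows with $\gamma=c\kappa/4$. ∎

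*Proof of Theorem 2(b).* The case $p=2$ follows from Plancherel's theorem and Hölder's inequality. The case $q=\infty$ follows from any finite $q$. So let $2<p<P$ and $2<q<\infty$, and put
$$Y=\Big(K^{-d}\sum_{\tau\in\mathcal D_K}\|F_\tau\|_p^q\Big)^{1/q}.$$
Call $\tau$ *heavy* if $\|F_\tau\|_p>K^\gamma Y$. Then
$$\sum_{\tau\text{ heavy}}\|F_\tau\|_p^2\le(K^\gamma Y)^{2-q}K^dY^q=K^{d-\gamma(q-2)}Y^2.$$
Apply (2) at scale $K$ to the heavy cubes, and Lemma 9 to the others. We get
$$\|F\|_p\le C_K\|F\|_{p,2}+C_\varepsilon\big(K^{-\gamma}+K^{\varepsilon-\gamma(q-2)/2}\big)K^{d/2}Y.$$
Fix $\varepsilon<\gamma(q-2)/2$. Then fix $K\ge2$ so large, independently of $N$, that for all $N\ge K$
$$\|F\|_p\le C_K\|F\|_{p,2}+\tfrac12K^{d/2-d/q}\Big(\sum_\tau\|F_\tau\|_p^q\Big)^{1/q}.\tag{14}$$

Let $D(N)$ be the best constant in $\|F\|_p\le D(N)N^{d/2-d/q}\|F\|_{p,q}$ for $N$-families of width $a$. Trivially $D(N)\le N^{d/2}$. In (14), apply Hölder's inequality to the first term and rescale each $F_\tau$. This gives
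$$D(N)\le C_K+\tfrac12D(N/K)\qquad(N\ge K).$$
Hence $D(N)\le2C_K+K^{d/2}$ for all $N$. ∎

*Proof of Corollary 3.* Apply Theorem 2 to
$$F_\theta(z)=\psi(z/N^2)\sum_{\xi\in\Xi\cap N\theta}c_\xi e^{i(x\cdot\xi/N+t|\xi|^2/N^2)}.$$
Each sum has $O(1)$ terms, so $\|F\|_{p,q}\lesssim N^{2(d+1)/p}\|c\|_{\ell^q}$. Restrict $F$ to $[0,N^2]^{d+1}$ and rescale. ∎

## 6. Proof of Theorem 1

The time interval is symmetric, so we may work with $e^{-it\Delta}$, whose symbol is $e^{it|\xi|^2}$. Let $\Lambda_0=\{0\}$, and for $j\ge1$ let
$$\Lambda_j=\mathbb Z^d\cap\big([-2^{j-1},2^{j-1})^d\setminus[-2^{j-2},2^{j-2})^d\big).$$

### Sufficiency

The case $s>s_*$ is the result of [S] and [L] quoted in the introduction. For the endpoint, let $P<p<\infty$ and $s_*=\alpha(p,q)>0$. We prove the stronger estimate
$$\|e^{-it\Delta}f\|_{L^p(\mathbb R^d\times[-1,1])}\lesssim\|(y_j)\|_{\ell^p},\qquad y_j=2^{js_*}\Big(\sum_{k\in\Lambda_j}\|\Box_kf\|_p^q\Big)^{1/q}.\tag{15}$$
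When $q\le p$, the right side is at most $\|(y_j)\|_{\ell^q}\sim\|f\|_{M^{s_*}_{p,q}}$.

Take a Schwartz function $\zeta$ on $\mathbb R$ with spectrum in $[-1,1]$ and $|\zeta|\ge1$ on $[-1,1]$. Fix $j$ and let $N=2^j$. Each $\theta\in\mathcal D_N$ contains exactly one point $k/N$ with $k\in\mathbb Z^d$. If $k\in\Lambda_j$, define $F_\theta$ by
$$F_\theta(Nx,N^2t)=\zeta(t)\,e^{-it\Delta}\Box_kf(x),$$
and otherwise put $F_\theta=0$. This is an $N$-family of fixed width.

Galilean invariance and the kernel bound at unit frequency give $\|e^{-it\Delta}\Box_kf\|_p\lesssim\langle t\rangle^{C}\|\Box_kf\|_p$. Hence $\|F_\theta\|_p\lesssim N^{(d+2)/p}\|\Box_kf\|_p$.

Let $\mathbb E_i$ average over the grid of *level-$i$ boxes*, which have spatial side $2^{-i}$ and time length $4^{-i}$. The function $v_j(x,t)=F^*(Nx,N^2t)$ is constant on level-$j$ boxes. For $|t|\le1$ it dominates $|\sum_{k\in\Lambda_j}e^{-it\Delta}\Box_kf|$. After rescaling, Proposition 6 reads
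$$\|\mathbb E_{j-n}v_j\|_p\lesssim2^{-\gamma n}y_j\qquad(0\le n\le j).\tag{16}$$

Put $S_j=v_0+\dots+v_j\in L^p$ and $S_{-1}=0$. By convexity and an interchange of sums,
$$S_J^p\le p\sum_{j=0}^Jv_jS_j^{p-1}=p\sum_{i=0}^J\big(S_i^{p-1}-S_{i-1}^{p-1}\big)\sum_{j=i}^Jv_j.$$
The bracket is nonnegative and constant on level-$i$ boxes. When integrating, we may therefore replace $v_j$ by $\mathbb E_iv_j$. This gives
$$\int S_J^p\le p\int S_J^{p-1}W,\qquad W=\sup_{i\ge0}\sum_{n\ge0}\mathbb E_iv_{i+n}.$$
By Hölder's inequality and (16),
$$\|S_J\|_p\le p\|W\|_p\le p\sum_{n\ge0}\Big(\sum_{i\ge0}\|\mathbb E_iv_{i+n}\|_p^p\Big)^{1/p}\lesssim\|(y_j)\|_{\ell^p}.$$
Letting $J\to\infty$ proves (15), since $\sum_k\Box_kf$ converges to $f$ in $\mathcal S'$.

### Necessity

Assume (1). For a finitely supported sequence $(c_k)$, let $u=\sum c_ke^{i(k\cdot x+t|k|^2)}$. Take a Schwartz function $\varphi$ with spectrum in the unit ball and $\varphi(0)=1$, and put $f_R(x)=\varphi(x/R)u(x,0)$ for $R\geq1$. Then $\|f_R\|_{M^s_{p,q}}\lesssim R^{d/p}\|\langle k\rangle^sc_k\|_{\ell^q}$, and
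$$e^{-it\Delta}f_R(x)=\sum_kc_ke^{i(k\cdot x+t|k|^2)}\big(e^{-itR^{-2}\Delta}\varphi\big)\Big(\frac{x+2tk}R\Big).$$
This differs from $\varphi(x/R)u(x,t)$ by $o(R^{d/p})$ in $L^p(\mathbb R^d\times[-1,1])$. Letting $R\to\infty$ gives
$$\|u\|_{L^p(\mathbb T^d\times[-1,1])}\lesssim\|\langle k\rangle^sc_k\|_{\ell^q}.\tag{17}$$

First take $c=1_{\Lambda_j}$. Then $\|u\|_p\gtrsim\|u\|_2\sim2^{jd/2}$. Also $|u|\gtrsim2^{jd}$ on
$$Q_j=\{|x|\le c_0 2^{-j},\ |t|\le c_0 4^{-j}\},$$
for a small constant $c_0>0$. So (17) forces $s\ge\max(d/2-d/q,\alpha(p,q))=s_*$.

Now let $s=s_*>0$. In each excluded case we contradict (17) as $J\to\infty$, using coefficients supported in $\Lambda_1\cup\dots\cup\Lambda_J$.

*Case $p\le P$.* Here $q>2$ and $s_*=d/2-d/q$. Taking $c_k=2^{-jd/2}$ on $\Lambda_j$ gives $J^{1/2}\lesssim J^{1/q}$, which is false.

*Case $p=\infty$.* Here $q>1$ and $s_*=d-d/q$. Taking $c_k=2^{-jd}$ on $\Lambda_j$ gives $J\sim u(0,0)\lesssim J^{1/q}$, which is false.

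*Case $P<p<q$.* Take $c_k=2^{-j(d-(d+2)/p)}$ on $\Lambda_j$. The right side of (17) is $\sim J^{1/q}$. Let $\Delta_j$ be smooth spatial Littlewood–Paley projections whose symbols are nonnegative and equal to $1$ on $\Lambda_j$. Interpolating between the exponents $2$ and $\infty$ gives $\sum_j\|\Delta_ju\|_p^p\lesssim\|u\|_p^p$.

The coefficients are nonnegative, so $|\Delta_ju|\gtrsim2^{j(d+2)/p}$ on $Q_j$ for $1\le j\le J$, if $c_0$ is small enough. Thus $\|\Delta_ju\|_p\gtrsim1$ for these $j$, and $J^{1/p}\lesssim J^{1/q}$, which is false. ∎
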